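\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\glie}{\mathfrak g}
\newcommand{\alie}{\mathfrak a}
\newcommand{\clie}{\mathfrak c}
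\newcommand{\zlie}{\mathfrak z}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\cyc}{\mathrm{cyc}}

\title[Anosov lattice actions and elliptic webs]{A short proof of the classification of volume-preserving Anosov actions by higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lee and Maldonado proved that a volume-preserving Anosov action of a lattice in a higher-rank simple Lie group is conjugate to an affine action on an infranilmanifold. We give a short proof. The translates of the stable and unstable foliations form a web whose tangent planes have the same linear position at every point. We show that this condition is elliptic, so that the planes are as regular across the leaves as along them. The canonical connection of the web then gives the affine structure. The conjugacy is as regular as the action, in class $C^r$ for every non-integer $r>2$ and for $r=\infty$.
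\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ is \textbf{Anosov} when $TM$ is the sum of two continuous invariant subbundles $E^s$ and $E^u$ that are contracted, at a uniform exponential rate, by the iterates of $Df$ and of $Df^{-1}$ respectively. A group action is \textbf{Anosov} when some element acts by such a diffeomorphism.

The model is $\SL(n,\Z)$ acting on the $n$-torus, and there are further examples on \textbf{infranilmanifolds}. These are the closed manifolds $\Pi\backslash N$, where $N$ is a simply connected nilpotent Lie group and $\Pi<N\rtimes\Aut(N)$ acts freely and properly discontinuously, with finite image in $\Aut(N)$. The diffeomorphisms of $\Pi\backslash N$ induced by the normalizer of $\Pi$ in $N\rtimes\Aut(N)$ are called \textbf{affine}.

Fisher conjectured that lattices in $\SL(n,\R)$, $n\ge3$, have no other smooth volume-preserving Anosov actions \cite[Conjecture~1.3]{Fis}. Lee and Maldonado proved this for lattices in all higher-rank simple Lie groups \cite[Theorem~1.1]{LM}. We give a short proof of their theorem, in a slightly sharper form.

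\begin{theorem}\label{thm:main}
Let $\Gamma$ be a lattice in a connected simple Lie group $G$ of real rank at least two, and let $M$ be a closed connected smooth manifold. Let $r>2$ be a non-integer or $r=\infty$. If $\alpha\colon\Gamma\to\Diff^r(M)$ is an Anosov action preserving a smooth positive density, then there is a $C^r$ diffeomorphism $\varphi$ from $M$ to an infranilmanifold such that $\varphi\circ\alpha(\gamma)\circ\varphi^{-1}$ is affine for every $\gamma\in\Gamma$.
\end{theorem}

In \cite{LM}, a $C^{2+\eta}$ action is given a $C^{2+\eta'}$ conjugacy for some $\eta'>0$, and the $C^\infty$ case is then obtained from the arguments of \cite{BRHW}. Here one argument covers both cases.

The new ingredient is a regularity theorem for webs, Theorem~\ref{thm:web}, which involves no dynamics. Its simplest case concerns four pairwise transverse H\"older line fields in the plane, each with uniformly smooth leaves. If their cross-ratio is constant, then they are smooth. Roughly, each field can be singular only in the codirection normal to its own leaves, while it is determined by the other three fields, which are regular in that codirection. For a lattice action, cocycle superrigidity supplies the analogue of a constant cross-ratio. Borel density shows that the foliations which see a given codirection determine all the others.

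\subsection{Motivation and history}
Zimmer's cocycle superrigidity theorem \cite{Zim,FM} describes the derivative of $\alpha$ in a measurable frame, and the difficulty is to make this frame regular. Katok, Lewis, and Zimmer \cite{KLZ} did so on tori by comparing it with stable bundles. Feres and Labourie \cite{FL} and Goetze and Spatzier \cite{GS} recovered the manifold under stronger dynamical hypotheses. Brown, Rodriguez Hertz, and Wang \cite{BRHW} proved smooth rigidity when $M$ is known to be a nilmanifold and the action lifts. For real-analytic actions with an ergodic volume, Rodriguez Hertz and Wang \cite{RHW} give a homogeneous model on an open dense set without any hyperbolicity.

The only earlier proof of the classification that we know is \cite{LM}, and we owe several things to it.
\begin{enumerate}
\item The algebra generated by the stable projections is introduced in \cite[\S3]{LM}. Our Lemma~\ref{lem:algebra} is the part of their description of it that we need, with a direct proof.
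\item The aim of a flat connection with parallel torsion is theirs. The count of weights in Lemma~\ref{lem:weights} and the trace identity in Lemma~\ref{lem:bianchi} are adapted from \cite[\S6]{LM}.
\item The concluding developing argument is classical and follows \cite[\S7]{LM}.
\end{enumerate}

The central part is different. In \cite{LM}, superrigidity is applied a second time to get a measurable invariant connection, and Butler's theorem on conformal structures makes it H\"older. A Prasad--Raghunathan subgroup, primitive weights, and a lemma on joining points by controlled paths then give a Lipschitz reduction of the frame bundle. This is improved to $C^{1+\beta}$ and reduced again, and the connection is corrected. We prove regularity first, after which the connection comes from linear algebra. None of the tools just listed is needed. Nor do we use Sage's classification of invariant subalgebras, the second Bianchi identity, or any rigidity theorem for actions on nilmanifolds.

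Theorem~\ref{thm:web} is a relative of Journ\'e's lemma \cite{Jou}, in which a single function is smooth along several foliations. In our situation each component of a map is smooth along only one foliation. The use of Fourier analysis and ellipticity in such questions goes back to \cite{LMM,HK,RT}, and the conormal nature of the singularities of an unstable bundle is studied in \cite{BGP}. Cawley \cite{Caw} used the foliations of several hyperbolic elements to obtain smoothness for $\SL(2,\Z)$ acting on the two-torus. The passage from a regular splitting to an invariant connection, and from there to an algebraic model, goes back to Kanai \cite{Kan} and to Benoist and Labourie \cite{BL}.

\subsection{Outline of proof and standing assumptions}
We may replace $G$ by its universal cover and $\Gamma$ by its preimage. The objects constructed below do not depend on $r$, so the case $r=\infty$ follows from the finite cases.

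\begin{setting}[Standing assumptions]\label{setting}
The Lie group $G$ is connected and simply connected, its Lie algebra $\glie$ is simple of real rank at least two, and $\Gamma<G$ is a lattice. The manifold $M$ is closed and connected of dimension $d>0$, and $V=\R^d$. The number $r>2$ is finite and not an integer. The action $\alpha\colon\Gamma\to\Diff^r(M)$ preserves a smooth positive probability density $\mu$, and $f=\alpha(\gamma_0)$ is Anosov. We write $\gamma x$ for $\alpha(\gamma)(x)$.
\end{setting}

After the preliminaries in \S\ref{sec2}, the proof has five steps.

\textbf{\S\ref{sec3}. A H\"older reduction.} Superrigidity gives a representation $\rho$ of $G$ on $V$. The frames that put all translates of $E^s$ and $E^u$ in model position form a H\"older reduction $P$ of the frame bundle to the centralizer $Z$ of $\rho(G)$.

\textbf{\S\ref{sec4}. Regularity.} The web is elliptic, and hence $P$ is $C^{r-1}$.

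\textbf{\S\ref{sec5}. The connection.} A $Z$-reduction has a canonical connection $\nabla$, which is therefore $\Gamma$-invariant. A Hopf argument shows that its torsion and the measurable metric given by superrigidity are parallel.

\textbf{\S\ref{sec6}. Flatness.} The first Bianchi identity forces the curvature to vanish. The torsion is then a nilpotent Lie bracket.

\textbf{\S\ref{sec7}. The conjugacy.} A parallel frame identifies the universal cover with a nilpotent group, on which everything acts affinely.

\section{Preliminaries}\label{sec2}

\subsection{Lie groups and lattices}\label{sec:lie}
All representations are continuous, real, and finite-dimensional. Those of $G$ are completely reducible, and $\glie=[\glie,\glie]$ acts in them with trace zero.

By the real Jordan decomposition, there are a Cartan decomposition $\glie=\mathfrak k\oplus\mathfrak p$, a maximal abelian subspace $\alie\subset\mathfrak p$, and $H\in\alie$ with the following property. In any representation of $G$, the eigenspace of $H$ with eigenvalue $t$ is the sum of the generalized eigenspaces of $\gamma_0$ of modulus $e^t$. We fix these choices. Each representation has an inner product in which $\mathfrak k$ is skew and $\mathfrak p$ is symmetric \cite{Mos}. The image of $G$ is then closed under transposition.

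\begin{theorem}[Borel density \cite{Bor}]\label{thm:borel}
Let $\rho$ be a representation of $G$. A polynomial in the entries of $\rho(g)^{\pm1}$ that vanishes for all $g\in\Gamma$ vanishes for all $g\in G$.
\end{theorem}

\begin{theorem}[Cocycle superrigidity \cite{Zim,FM}]\label{thm:super}
Let $\Gamma$ act ergodically on a standard probability space, preserving the measure. Let $\mathcal B$ be a measurable $\GL(V)$-valued cocycle with $\log\|\mathcal B(\gamma,\cdot)^{\pm1}\|$ integrable for each $\gamma$. Then $\mathcal B$ is measurably cohomologous to $\rho(\gamma)\kappa(\gamma,x)$, where $\rho$ is a representation of $G$ on $V$ and $\kappa$ is a cocycle with values in a compact group centralizing $\rho(G)$.
\end{theorem}

\subsection{Anosov diffeomorphisms}
A continuous distribution $E$ on an open subset of $V$ has \textbf{uniformly $C^r$ leaves} if each point $x$ lies on an integral manifold of $E$ which is the graph of a $C^r$ map from a ball about $0$ in $E(x)$ to $E(x)^\perp$. We require the radius to be bounded below, and the $C^r$ norm above, locally uniformly in $x$.

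\begin{theorem}[\cite{Ano,HPS}]\label{thm:anosov}
The stable and unstable bundles of a $C^r$ Anosov diffeomorphism are H\"older, and have uniformly $C^r$ leaves in every smooth chart. If the diffeomorphism preserves $\mu$, then it is ergodic.
\end{theorem}

\subsection{Differential geometry}
A frame at $x\in M$ is an isomorphism $b\colon V\to T_xM$. A reduction of the frame bundle $\Fr(TM)$ to a closed subgroup of $\GL(V)$ is H\"older, or $C^t$, if it has local sections of that class. A connection with continuous coefficients has a parallel transport $\Tcal_c$ along every piecewise $C^1$ path $c$. The following lemma goes back to Hartman and Wintner \cite{HW}.

\begin{lemma}\label{lem:flat}
Let $\omega$ be a continuous one-form on a ball, with values in the skew matrices, such that $d\omega+\omega\wedge\omega=0$ as distributions. Then the connection $d+\omega$ has a $C^1$ parallel frame on the ball.
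\end{lemma}

\begin{proof}
The mollifications $\omega_\eps$ converge locally uniformly to $\omega$. Their curvatures $\omega_\eps\wedge\omega_\eps-(\omega\wedge\omega)_\eps$ converge locally uniformly to zero. The holonomy of a smooth orthogonal connection around a triangle differs from the identity by at most the integral of the norm of its curvature. In the limit, $d+\omega$ has trivial holonomy around every triangle. Radial transport from the center thus gives a frame that is parallel along every segment. It has continuous partial derivatives.
\end{proof}

\subsection{Nilpotent groups}
We use three classical results.

\begin{theorem}\label{thm:classical}
\leavevmode
\begin{enumerate}
\item \textup{(Jacobson \cite{Jac})} A finite-dimensional real Lie algebra with an invertible derivation is nilpotent.
\item \textup{(Cartan; see \cite{Ste})} Let $N$ be a Lie group with left Maurer--Cartan form $\theta_N$. Let $\theta$ be a $C^1$ one-form on a connected, simply connected manifold, with values in the Lie algebra of $N$ and with $d\theta(X,Y)=-[\theta X,\theta Y]$. Then $\theta=\Phi^*\theta_N$ for a $C^1$ map $\Phi$ to $N$, unique up to left translation.
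\item \textup{(Auslander \cite[Theorem~1]{Aus})} Let $N$ be a simply connected nilpotent Lie group and $C<\Aut(N)$ a compact group. A discrete cocompact subgroup of $N\rtimes C$ has finite image in $C$.
\end{enumerate}
\end{theorem}

\section{The H\"older reduction $P$}\label{sec3}

This section proves the following.

\begin{theorem}\label{thm:reduction}
There are a representation $\rho$ of $G$ on $V$, a splitting $V=V^s\oplus V^u$, and a H\"older reduction $P\subset\Fr(TM)$ to the centralizer $Z$ of $\rho(G)$ in $\GL(V)$, such that
\begin{equation}\label{eq:equiv}
D_x\alpha(\gamma)P_x=P_{\gamma x}\,\rho(\gamma),\qquad bV^s=E^s_x,\qquad bV^u=E^u_x
\end{equation}
for all $\gamma\in\Gamma$, $x\in M$, and $b\in P_x$.
\end{theorem}

\subsection{The measurable frame}
Theorems~\ref{thm:super} and~\ref{thm:anosov} give a representation $\rho$, a measurable frame $B$, and a cocycle $\kappa$ with values in a compact group $K<Z$ such that, almost everywhere,
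\begin{equation}\label{eq:frame}
D_x\alpha(\gamma)B_x=B_{\gamma x}\,\rho(\gamma)\kappa(\gamma,x).
\end{equation}
We give $V$ an inner product as in \S\ref{sec:lie}. Averaging over $K$ preserves its properties, so we take it to be $K$-invariant.

By Poincar\'e recurrence, for almost every $x$ the frames $B_{f^nx}$ return to a compact set along a sequence $n\to+\infty$, and also along a sequence $n\to-\infty$. If $B_xv\in E^s_x$, then \eqref{eq:frame} gives $\rho(\gamma_0)^nv\to0$ along the first sequence. So $v$ lies in the sum $V^s$ of the negative eigenspaces of $H$. Likewise $B_x^{-1}E^u_x$ lies in the sum $V^u$ of the positive eigenspaces. Counting dimensions, $H$ is invertible on $V$, and
\begin{equation}\label{eq:match}
B_xV^s=E^s_x,\qquad B_xV^u=E^u_x\qquad\text{almost everywhere.}
\end{equation}
In particular $\rho$ is nontrivial, and we regard $\glie$ as a subalgebra of $\End(V)$. Let $V=\bigoplus V_\lambda$ be the decomposition into weight spaces of $\alie$. Every weight has $\lambda(H)\neq0$. The Lie algebra $\zlie$ of $Z$ is the commutant of $\glie$, and it preserves each $V_\lambda$.

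\begin{lemma}\label{lem:weights}
A nonzero $G$-invariant subspace $U\subset V$ meets both $V^s$ and $V^u$ nontrivially. Its weights do not lie on one line through the origin, and there are at least three of them. Each of $\rho(G)V^s$ and $\rho(G)V^u$ spans $V$.
\end{lemma}

\begin{proof}
On $U$, the map $H$ is invertible with trace zero, so it has eigenvalues of both signs. The simple algebra $\glie$ thus acts faithfully on $U$, and the weights of $U$ span $\alie^*$, whose dimension is at least two. Their sum with multiplicities is zero, so there are at least three. Finally, an invariant complement to the span of $\rho(G)V^s$ does not meet $V^s$, and must be zero. The same holds for $V^u$.
\end{proof}

\subsection{The algebra of stable projections}
Let $q$ be the projection onto $V^s$ along $V^u$, and put $q_g=\rho(g)q\rho(g)^{-1}$ for $g\in G$. Let $\Acal\subset\End(V)$ be the unital algebra generated by the $q_\gamma$ with $\gamma\in\Gamma$. By Borel density it contains every $q_g$. So $\Acal$ is normalized by $\rho(G)$, and it is closed under transposition because $q$ is symmetric. In particular, $\Acal$ is semisimple and the form $\tr(SS')$ is nondegenerate on it.

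\begin{lemma}\label{lem:algebra}
The algebra $\Acal$ contains $\glie$. Hence its commutant is $\zlie$.
\end{lemma}

\begin{proof}
For $X\in\glie$ write $X=a(X)+z(X)$, where $a(X)\in\Acal$ and $z(X)$ is orthogonal to $\Acal$ for the trace form. The projection onto $\Acal$ commutes with left and right multiplication by $\Acal$, and with conjugation by $\rho(G)$. For $S\in\Acal$ we have $[X,S]\in\Acal$, and therefore $[X,S]=[a(X),S]$. Thus $z(X)$ commutes with $\Acal$. Also $a([X,Y])=[X,a(Y)]=[a(X),a(Y)]$. It follows that $a$ and $z$ are commuting representations of $\glie$.

Suppose $z\ne0$, and let $U$ be an isotypic component of $z$ on which $z$ is nontrivial. It is invariant under $\Acal$ and $z(\glie)$, and so under $\glie$. Write $U=U^s\oplus U^u$, where $U^s=U\cap V^s$ and $U^u=U\cap V^u$. Both summands are nonzero by Lemma~\ref{lem:weights}. They are invariant under $z(\glie)$ and $H$, hence under $a(H)$.

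Let $m_-$ and $m_+$ be the least and greatest eigenvalues of $z(H)$ on $U$. An eigenspace of $a(H)$ in $U^s$ or $U^u$ is a $z$-submodule of the isotypic module $U$. It therefore contains eigenvectors of $z(H)$ for both $m_-$ and $m_+$. Since $H=a(H)+z(H)$, the eigenvalues of $a(H)$ are less than $-m_+$ on $U^s$ and greater than $-m_-$ on $U^u$.

Let $0\ne X\in\glie$ satisfy $[H,X]=tX$. Then $z(X)$ is nonzero on $U$ and shifts the eigenvalues of $z(H)$ by $t$, so $t\le m_+-m_-$. As $a(X)$ shifts the eigenvalues of $a(H)$ by the same $t$, it maps $U^s$ into $U^s$. Such $X$ span $\glie$, so $U^s$ is $\glie$-invariant. This contradicts Lemma~\ref{lem:weights}.

Hence $z=0$, and the commutant of $\Acal$ lies in $\zlie$. Conversely, $\zlie$ commutes with $H$ and $\rho(G)$, and so with every $q_g$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}
Choose a finite set $\Sigma\subset\Gamma$ containing the identity such that the $q_\gamma$, $\gamma\in\Sigma$, generate $\Acal$. Let $Q_\gamma(x)$ be the projection of $T_xM$ onto the stable space of $\alpha(\gamma\gamma_0\gamma^{-1})$ along its unstable space. It is H\"older in $x$. By \eqref{eq:frame} and \eqref{eq:match}, $Q_\gamma(x)=B_xq_\gamma B_x^{-1}$ almost everywhere. Define
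\[
P_x=\{b\in\Fr(T_xM): Q_\gamma(x)=bq_\gamma b^{-1}\text{ for all }\gamma\in\Sigma\}.
\]

The $Q_\gamma(x)$ satisfy all polynomial relations among the $q_\gamma$, and polynomials in them have the same traces as the corresponding polynomials in the $q_\gamma$. This holds for almost every $x$, hence for every $x$ by continuity. So $T_xM$ is an $\Acal$-module with the same character as $V$. Since $\Acal$ is semisimple, the two modules are isomorphic, and $P_x\neq\emptyset$. By Lemma~\ref{lem:algebra}, $P_x$ is a single $Z$-orbit.

In a chart, $(Q_\gamma(x))_{\gamma\in\Sigma}$ is now a H\"older map into the conjugation orbit of $(q_\gamma)_{\gamma\in\Sigma}$. Like any orbit of a real algebraic action, this is an embedded submanifold, and it is diffeomorphic to $\GL(V)/Z$. Thus $P$ is a H\"older reduction. We have $P_x=B_xZ$ almost everywhere, so \eqref{eq:equiv} holds almost everywhere, and then everywhere by continuity. \qed

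\section{Elliptic webs and the $C^{r-1}$ regularity of $P$}\label{sec4}

The goal of this section is the following.

\begin{theorem}\label{thm:regular}
The reduction $P$ is $C^{r-1}$. In particular, so are $E^s$ and $E^u$.
\end{theorem}

\subsection{A regularity theorem for webs}

\begin{theorem}\label{thm:web}
Let $\pi_1,\dots,\pi_l$ be smooth maps from a manifold $Y$ to Grassmannians of $V$. Assume the following ellipticity condition.
\begin{enumerate}
\item[(E)] For all $y\in Y$, $0\neq\xi\in V^*$, and $0\ne w\in T_yY$, there is $j$ such that $\xi$ does not vanish on $\pi_j(y)$ and $D_y\pi_j(w)\neq0$.
\end{enumerate}
Let $\sigma$ be a H\"older map from an open subset of $V$ to $Y$. If each distribution $E_j=\pi_j\circ\sigma$ has uniformly $C^r$ leaves, then $\sigma$ is locally $C^{r-1}$.
\end{theorem}

\begin{proof}
Fix a point $x_*$, and use charts to regard $\sigma$ and the $\pi_j$ as vector-valued near $x_*$ and $\sigma(x_*)$. After multiplication by a cutoff equal to one near $x_*$, the map $\sigma$ is defined on $V$ with compact support. Let $\beta\in(0,1)$ be a H\"older exponent of $\sigma$. Let $t,t'$ be non-integers with
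\[
\beta\le t<t'\le\min\{r-1,\ t+\beta^2\}.
\]
We assume that $\sigma$ is $C^t$ near $x_*$ and prove that it is $C^{t'}$ near $x_*$. Finitely many such steps give the theorem.

Fix an integer $n>r$ and a small closed ball $D$ centered at $x_*$. Write $\Delta_v\sigma(x)=\sigma(x+v)-\sigma(x)$. For $x_0\in D$, put $L_j=D_{\sigma(x_0)}\pi_j$. All constants below are uniform in $x_0\in D$.

\begin{claim}\label{claim:diff}
For every unit vector $v\in E_j(x_0)$, every $x\in V$, and $0<\eps\le1$,
\[
|L_j\Delta^n_{\eps v}\sigma(x)|\le C(\eps+|x-x_0|)^{t'}.
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:diff}]
As $\sigma$ is bounded, we may assume that $R=\eps+|x-x_0|$ is small. Let $p$ be the Taylor polynomial of $\sigma$ at $x_0$ of degree $\lfloor t\rfloor$, and put $e=\sigma-p$. For $y,y'$ at distance $O(R)$ from $x_0$,
\begin{equation}\label{eq:taylor}
|e(y)|\le CR^t,\qquad |e(y)-e(y')|\le CR^{t-\beta}|y-y'|^\beta.
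\end{equation}
The second bound is the $t$-H\"older condition if $t<1$, and follows from $|De|\le CR^{t-1}$ if $t>1$. Both $\sigma(y)$ and $p(y)$ are within $O(R^\beta)$ of $\sigma(x_0)$, so
\begin{equation}\label{eq:linear}
\pi_j(\sigma(y))-\pi_j(p(y))=L_je(y)+O(R^{t+\beta}).
\end{equation}

Let $v'$ be the orthogonal projection of $v$ to $E_j(x)$. Then $|v'-v|\le CR^\beta$. Lift the segment $\tau\mapsto\tau v'$ to the leaf of $E_j$ through $x$, viewed as a graph. This gives a curve $c$ with $c(0)=x$ and $c'(0)=v'$, such that $c$ is bounded in $C^r$ and $E_j\circ c$ is bounded in $C^{r-1}$. For $k=0,\dots,n$,
\begin{equation}\label{eq:curve}
|c(k\eps)-(x+k\eps v)|\le C(\eps R^\beta+\eps^2)\le CR^{1+\beta}.
\end{equation}
The function $\phi=E_j\circ c-\pi_j\circ p\circ c$ is bounded in $C^{r-1}$, so $\Delta_\eps^n\phi(0)=O(\eps^{r-1})$. On the other hand, \eqref{eq:taylor}--\eqref{eq:curve} give
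\[
\phi(k\eps)=L_je(c(k\eps))+O(R^{t+\beta})=L_je(x+k\eps v)+O(R^{t+\beta^2}),
\]
because $t-\beta+\beta(1+\beta)=t+\beta^2$. Take the $n$th difference in $k$ and use $\Delta^n_{\eps v}p=0$.
\end{proof}

\begin{claim}\label{claim:LP}
Let $\psi$ be a Schwartz function with $\widehat\psi$ supported in $\{\frac12\le|\xi|\le2\}$, and put $\psi_\eps=\eps^{-d}\psi(\cdot/\eps)$. Then $|\psi_\eps*\sigma|\le C_\psi\,\eps^{t'}$ on $D$ for $0<\eps\le1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:LP}]
Choose orthonormal bases $(v_{jk})_k$ of the spaces $E_j(x_0)$, continuously in $x_0\in D$. The operator $L_j\Delta^n_{v_{jk}}$ has Fourier multiplier
\[
m_{jk}(\xi)=(e^{i\xi(v_{jk})}-1)^nL_j.
\]
For $|\xi|\le2$, the scalar factor vanishes only when $\xi(v_{jk})=0$. By (E), the Hermitian matrix $S(\xi)=\sum m_{jk}^*m_{jk}$ is invertible for $\frac12\le|\xi|\le2$. Define matrix-valued kernels by $\widehat K_{jk}=\widehat\psi\,S^{-1}m_{jk}^*$. They are bounded in Schwartz space uniformly in $x_0$, and $\sum\widehat K_{jk}m_{jk}=\widehat\psi\,I$. Rescaling this identity and evaluating at $x_0$ gives
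\[
\psi_\eps*\sigma(x_0)=\sum_{j,k}\int K_{jk}(y)\,L_j\Delta^n_{\eps v_{jk}}\sigma(x_0-\eps y)\,dy.
\]
By Claim~\ref{claim:diff}, each term is at most $C\eps^{t'}\int|K_{jk}(y)|(1+|y|)^{t'}dy$.
\end{proof}

Now take a Littlewood--Paley decomposition $\sigma=\sigma_0+\sum_{k\ge1}\sigma_k$, with $\sigma_0$ smooth and $\sigma_k=\psi_{2^{-k}}*\sigma$. Applying Claim~\ref{claim:LP} to the derivatives of $\psi$ gives $|D^m\sigma_k|\le C_m2^{k(m-t')}$ on $D$ for every $m$. For $m=\lfloor t'\rfloor$, the series therefore converges in $C^m(D)$, and for $x,y\in D$,
\[
|D^m\sigma(x)-D^m\sigma(y)|\le C\sum_{k\ge0}2^{k(m-t')}\min\{1,2^k|x-y|\}\le C|x-y|^{t'-m}.
\]
Thus $\sigma$ is $C^{t'}$ on $D$.
\end{proof}

\subsection{Ellipticity of the stable and unstable web}
Let $\Wcal$ be the family of all subspaces $\rho(\gamma)V^s$ and $\rho(\gamma)V^u$ with $\gamma\in\Gamma$.

\begin{lemma}\label{lem:elliptic}
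There are $W_1,\dots,W_l\in\Wcal$ with the following property. For every $0\ne\xi\in V^*$ and $A\in\End(V)\setminus\zlie$, some $W_j$ satisfies $\xi|_{W_j}\neq0$ and $AW_j\not\subset W_j$.
\end{lemma}

\begin{proof}
Suppose that $A$ preserves every $W\in\Wcal$ on which $\xi$ does not vanish. Then the function
\[
g\longmapsto\|\xi\circ q_g\|^2\,\|(I-q_g)Aq_g\|^2
\]
vanishes on $\Gamma$, hence on $G$ by Borel density. Both factors are real-analytic on the connected group $G$, and the first is not identically zero by Lemma~\ref{lem:weights}. So the second vanishes, and $A$ preserves every $\rho(g)V^s$. Exchanging $q_g$ and $I-q_g$ shows that $A$ preserves every $\rho(g)V^u$. Hence $A$ commutes with $\Acal$, and $A\in\zlie$ by Lemma~\ref{lem:algebra}.

Each pair $(\xi,A)$ in the statement thus has a suitable $W\in\Wcal$, and this $W$ works for all nearby pairs. Since $\zlie$ preserves every $W$, it is enough to consider $\xi$ and $A$ in the unit spheres of $V^*$ and $\End(V)/\zlie$. Compactness gives a finite subfamily.
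\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Put $Y=\GL(V)/Z$ and $\pi_j(bZ)=bW_j$. At the identity coset, $D\pi_j$ kills $A+\zlie$ exactly when $AW_j\subset W_j$. So Lemma~\ref{lem:elliptic} is condition (E) at that point, and (E) follows at every point by $\GL(V)$-equivariance.

In a chart, $P$ is a H\"older map $\sigma$ to $Y$. By \eqref{eq:equiv}, each $\pi_j\circ\sigma$ is the image of $E^s$ or $E^u$ under some $\alpha(\gamma)$. It is the stable or unstable bundle of a conjugate of $f$, so it has uniformly $C^r$ leaves. Theorem~\ref{thm:web} applies.
\end{proof}

\section{The invariant connection $\nabla$ and its parallel tensors}\label{sec5}

Let $GL(V)$ act in the usual way on $\mathcal V=\Hom(\bigwedge^2V,V)$. We prove the following.

\begin{theorem}\label{thm:connection}
There is a $\Gamma$-invariant connection $\nabla$ on $M$ of class $C^{r-2}$, with torsion $T$, and there are a $G$-fixed $T_0\in\mathcal V$ and a $C^1$ reduction $P_*\subset P$ to the compact group
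\[
C=\{z\in Z\cap\mathrm O(V): z\cdot T_0=T_0\},
\]
such that parallel transport preserves $P_*$ and $T(bu,bv)=bT_0(u,v)$ for all $b\in P_*$.
\end{theorem}

\subsection{The canonical connection}
We use the standard normalization of torsion for a structure with zero first prolongation; see \cite[Chapter~VII]{Ste}. Define
\[
\partial\colon\Hom(V,\zlie)\to\mathcal V,\qquad \partial A(u,v)=A(u)v-A(v)u.
\]
This map is injective. Indeed, if $\partial A=0$, $u\in V^s$, and $v\in V^u$, then $A(u)v=A(v)u$ lies in $V^u\cap V^s=0$. So $A(u)$ kills $V^u$, hence $\rho(G)V^u$, and $A(u)=0$ by Lemma~\ref{lem:weights}. Likewise $A(v)=0$.

The group $Z\rho(G)$ preserves the image of $\partial$ and is closed under transposition. It therefore preserves the orthogonal complement $\mathcal N$ of this image in $\mathcal V$.

\begin{proposition}\label{prop:canonical}
There is a unique connection $\nabla$ that preserves $P$ and whose torsion, read in frames of $P$, lies in $\mathcal N$. It is $C^{r-2}$ and $\Gamma$-invariant.
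\end{proposition}

\begin{proof}
Let $b$ be a local $C^{r-1}$ section of $P$. Write $[bu,bv]=b\,c(u,v)$, where $c$ is a $\mathcal V$-valued function of class $C^{r-2}$. The connections preserving $P$ are given by $\nabla_{bu}(bv)=bA(u)v$, with $A$ a function into $\Hom(V,\zlie)$. The torsion in the frame $b$ is $\partial A-c$. Exactly one $A$ puts this in $\mathcal N$, and that $A$ is $C^{r-2}$. Since $\mathcal N$ is $Z$-invariant, the condition does not depend on $b$, and the local connections agree.

By \eqref{eq:equiv}, the frame $(\alpha(\gamma)_*b)\rho(\gamma)^{-1}$ is a section of $P$. In this frame, the coefficient and the torsion of $\alpha(\gamma)_*\nabla$ are the images of $A$ and $\partial A-c$ under $\rho(\gamma)$. They lie in $\Hom(V,\zlie)$ and $\mathcal N$, so $\alpha(\gamma)_*\nabla=\nabla$ by uniqueness.
\end{proof}

\begin{lemma}\label{lem:torsion}
For almost every $x$, the tensor $B_x^*T\in\mathcal V$ is fixed by $G$.
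\end{lemma}

\begin{proof}
Write $T^B(x)=B_x^*T$. Invariance of $T$ and \eqref{eq:frame} give $|T^B(\gamma x)|=|\rho(\gamma)\cdot T^B(x)|$. Apply Poincar\'e recurrence to $\gamma'=\gamma\gamma_0\gamma^{-1}$. For almost every $x$, the vectors $\rho(\gamma')^n\cdot T^B(x)$ are bounded along a sequence $n\to+\infty$ and along a sequence $n\to-\infty$. Hence $\Ad(\gamma)H$ annihilates $T^B(x)$. By Borel density, the elements $\Ad(\gamma)H$, $\gamma\in\Gamma$, span a nonzero ideal of $\glie$, which is all of $\glie$.
\end{proof}

\subsection{Invariant tensors are parallel}
We remove $\rho(\gamma_0)$ from the derivative of $f$ by setting
\[
F_x=D_xf\circ b\rho(\gamma_0)^{-1}b^{-1}\colon T_xM\to T_{fx}M,\qquad b\in P_x.
\]
This does not depend on $b$. Since parallel transport preserves $P$ and $f$ preserves $\nabla$,
\begin{equation}\label{eq:commute}
F_y\Tcal_c=\Tcal_{f\circ c}F_x\qquad\text{for every path $c$ from $x$ to $y$.}
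\end{equation}
By \eqref{eq:frame}, $F_xB_x=B_{fx}\kappa(\gamma_0,x)$. Therefore $F$ preserves the measurable Riemannian metric $h$ for which $B$ is orthonormal. It also preserves $T$, by Lemma~\ref{lem:torsion}. The next lemma is a form of Hopf's argument, familiar from Liv\v sic theory.

\begin{lemma}\label{lem:hopf}
A measurable $F$-invariant tensor field $S$ agrees almost everywhere with a $C^1$ parallel tensor field.
\end{lemma}

\begin{proof}
Let $X$ be a $C^1$ vector field tangent to $E^s$, and fix a time $\tau$. Let $c$ be the orbit segment of $X$ of duration $\tau$ from $x$ to a point $y$. The map $x\mapsto y$ is a $C^1$ diffeomorphism, so it preserves null sets. By \eqref{eq:commute}, for almost every $x$ and all $n$,
\[
|S_y-\Tcal_cS_x|_h=|S_{f^ny}-\Tcal_{f^n\circ c}S_{f^nx}|_h.
\]
Choose a compact set $\Lambda$ with $\mu(\Lambda)>\frac12$ on which $S$ and $h$ are continuous. By the ergodic theorem, for almost every $x$ there are infinitely many $n>0$ with both $f^nx$ and $f^ny$ in $\Lambda$. The length of $f^n\circ c$ tends to zero, so the right side tends to zero along these $n$. Thus $S_y=\Tcal_cS_x$ for almost every $x$. The same holds for fields tangent to $E^u$.

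Given $x_0$, Theorem~\ref{thm:regular} provides $C^1$ fields $X_1,\dots,X_d$, each tangent to $E^s$ or $E^u$, that form a basis at $x_0$. For $\tau\in\R^d$, let $c(x,\tau)$ be the path from $x$ that follows each $X_i$ in turn for time $\tau_i$, and let $y(x,\tau)$ be its endpoint. For each $\tau$ and almost every $x$,
\begin{equation}\label{eq:hopf}
S_{y(x,\tau)}=\Tcal_{c(x,\tau)}S_x.
\end{equation}
By Fubini's theorem, there are points $x$ arbitrarily close to $x_0$ for which \eqref{eq:hopf} holds for almost every $\tau$. For $x$ close enough, $y(x,\cdot)$ is a $C^1$ chart containing $x_0$, and the right side of \eqref{eq:hopf} is continuous in $\tau$. So $S$ has a continuous version near $x_0$, and hence on $M$.

For this version, \eqref{eq:hopf} holds for all $x$ and $\tau$. Write $\nabla=d+\omega$ in a smooth chart and put $w=\sum\tau_iX_i(x)$. Then $y(x,\tau)=x+w+o(\tau)$ and $\Tcal_{c(x,\tau)}=I-\omega_x(w)+o(\tau)$. Hence $S$ is differentiable with $dS=-\omega\cdot S$. So it is $C^1$ and parallel.
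\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connection}]
By Lemma~\ref{lem:hopf}, $T$ is $C^1$ and parallel, and we may replace $h$ by a $C^1$ parallel version. Choose $x_0$ such that $B_{x_0}$ lies in $P$, is orthonormal for this version, and has $T_0=B_{x_0}^*T$ fixed by $G$. Let $P_*$ be the set of $h$-orthonormal frames $b\in P$ with $b^*T=T_0$. Parallel transport preserves $P_*$. As $M$ is connected, every fiber of $P_*$ is nonempty, and is a single $C$-orbit. In a chart, the $C^1$ tensors $(Q_\gamma)_{\gamma\in\Sigma}$, $h$, and $T$ together take values in one $\GL(V)$-orbit with stabilizer $C$. Hence $P_*$ is $C^1$.
\end{proof}

\section{Flatness of $\nabla$ and the nilpotent Lie algebra}\label{sec6}

For $u,v\in V$, put $[u,v]=-T_0(u,v)$ and $\ad_uv=[u,v]$. Both $\glie$ and the Lie algebra $\clie$ of $C$ act by derivations of this bracket. In particular, $[V_\lambda,V_{\lambda'}]\subset V_{\lambda+\lambda'}$.

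\begin{theorem}\label{thm:flat}
The connection $\nabla$ has $C^1$ parallel frames near every point, and $[\cdot,\cdot]$ is a nilpotent Lie bracket on $V$.
\end{theorem}

\subsection{An algebraic lemma}

\begin{lemma}\label{lem:bianchi}
Let $R\in\Hom(\bigwedge^2V,\clie)$ satisfy
\begin{equation}\label{eq:bianchi}
\sum_{\cyc}R(u,v)w=\sum_{\cyc}[[u,v],w]\qquad\text{for all }u,v,w\in V.
\end{equation}
Then $R=0$.
\end{lemma}

\begin{proof}
Take $u\in V_\lambda$ and $v\in V_{\lambda'}$. The image of $R(u,v)$ is $G$-invariant, since $\clie\subset\zlie$. If $w\in V_\nu$ with $\nu\ne\lambda,\lambda'$, then the $V_\nu$-component of the left side of \eqref{eq:bianchi} is $R(u,v)w$. The right side lies in $V_{\lambda+\lambda'+\nu}$.

If $\lambda+\lambda'\ne0$, it follows that $R(u,v)w=0$. The image of $R(u,v)$ then lies in $V_\lambda+V_{\lambda'}$, and is zero by Lemma~\ref{lem:weights}.

Suppose $\lambda'=-\lambda$. Then $[u,v]=0$, as $0$ is not a weight. The space $U=\bigoplus_{\nu\notin\R\lambda}V_\nu$ is preserved by $\clie$, $H$, $\ad_u$, and $\ad_v$. On $U$, equation \eqref{eq:bianchi} gives
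\[
R(u,v)=\ad_v\ad_u-\ad_u\ad_v.
\]
If $D=H$ or $D\in\clie$, then $D\ad_v-\ad_vD=\ad_{Dv}$, and so
\begin{equation}\label{eq:trace}
\tr_U\bigl(D\,R(u,v)\bigr)=\tr_U(\ad_{Dv}\ad_u).
\end{equation}
For $D=H$ the left side is zero, because $H$ is symmetric and $R(u,v)$ is skew. Since $Hv=-\lambda(H)v$ and $\lambda(H)\ne0$, we get $\tr_U(\ad_v\ad_u)=0$ for all $v\in V_{-\lambda}$. Now take $D=R(u,v)$. As $Dv\in V_{-\lambda}$, equation \eqref{eq:trace} gives $\tr_U(R(u,v)^2)=0$. The skew map $R(u,v)$ therefore vanishes on $U$. All weights of its image lie in $\R\lambda$, so the image is zero by Lemma~\ref{lem:weights}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}
Let $b$ be a $C^1$ section of $P_*$ over a coordinate ball, and let $\theta=b^{-1}$ be the dual coframe. In this frame $\nabla=d+\omega$, where $\omega$ is continuous and $\clie$-valued. The torsion form
\[
\Theta=d\theta+\omega\wedge\theta=T_0(\theta\,\cdot\,,\theta\,\cdot\,)
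\]
is $C^1$. The coefficients of the $\clie$-valued curvature form $\Omega=d\omega+\omega\wedge\omega$ are distributions of order at most one. They can be multiplied by $C^1$ functions, and the Leibniz rule holds for $\omega\wedge\theta$, as one sees by mollifying $\omega$. Differentiating the definition of $\Theta$ gives the first Bianchi identity
\[
\Omega\wedge\theta=d\Theta+\omega\wedge\Theta.
\]
The right side involves only classical first derivatives. Its value on vector fields $X_1,X_2,X_3$ is, as usual,
\[
\theta\sum_{\cyc}\bigl((\nabla_{X_1}T)(X_2,X_3)+T(T(X_1,X_2),X_3)\bigr).
\]
Since $\nabla T=0$, the distribution $R(u,v)=\Omega(bu,bv)$ satisfies \eqref{eq:bianchi}.

The right side of \eqref{eq:bianchi} is constant. Pairing $R$ with a test function of integral one therefore gives an element of $\Hom(\bigwedge^2V,\clie)$ satisfying \eqref{eq:bianchi}, which is zero by Lemma~\ref{lem:bianchi}. Such test functions span all test functions, so $\Omega=0$. Lemma~\ref{lem:flat} now gives parallel frames, and \eqref{eq:bianchi} becomes the Jacobi identity. The derivation $H$ is invertible, so the Lie algebra $V$ is nilpotent by Theorem~\ref{thm:classical}(1). \qed

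\section{The developing map and the affine conjugacy}\label{sec7}

We complete the proof of Theorem~\ref{thm:main}. Let $N$ be the simply connected nilpotent Lie group with Lie algebra $(V,[\cdot,\cdot])$, and regard $C$ as a subgroup of $\Aut(N)$. Lift $\nabla$, $h$, and $P_*$ to the universal cover $\widetilde M$.

\subsection{The developing map}
Local parallel frames are unique up to a constant matrix. By Theorem~\ref{thm:flat}, a frame of $P_*$ therefore extends to a parallel section $b$ of $P_*$ over $\widetilde M$. In a smooth chart it solves $db=-\omega b$ with $\omega$ of class $C^{r-2}$, so $b$ is $C^{r-1}$. Put $\theta=b^{-1}$.

\begin{proposition}\label{prop:develop}
There is a $C^r$ diffeomorphism $\Phi\colon\widetilde M\to N$ with $\Phi^*\theta_N=\theta$. It conjugates every $C^2$ diffeomorphism of $\widetilde M$ that preserves $\nabla$ to an element of $N\rtimes\Aut(N)$.
\end{proposition}

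\begin{proof}
For $u,v\in V$, the fields $bu$ and $bv$ are parallel, so $[bu,bv]=-T(bu,bv)=b[u,v]$. Thus $\theta$ satisfies the Maurer--Cartan equation, and Theorem~\ref{thm:classical}(2) gives a $C^1$ map $\Phi$ with $\Phi^*\theta_N=\theta$. This equation expresses $D\Phi$ as a smooth function of $\Phi$ and $\theta$, so $\Phi$ is $C^r$ by induction. Moreover, $\Phi$ is a local isometry from $h$ to a left-invariant metric on $N$. The metric $h$ is complete because $M$ is compact, so $\Phi$ is a covering. As $N$ is simply connected, $\Phi$ is a diffeomorphism.

If a diffeomorphism $\Psi$ preserves $\nabla$, then it carries $b$ to a parallel frame. Hence $\Psi_*(bu)=bAu$ for a constant $A\in\GL(V)$. Since $\Psi_*$ preserves brackets of vector fields, $A$ is a Lie algebra automorphism, and it integrates to $\bar A\in\Aut(N)$. Both $\Phi\circ\Psi$ and $\bar A\circ\Phi$ pull $\theta_N$ back to $A\theta$. They differ by a left translation, by Theorem~\ref{thm:classical}(2).
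\end{proof}

\subsection{The deck group and the conjugacy}
Deck transformations preserve $\nabla$ and $P_*$. So $\Phi$ conjugates the deck group to a subgroup $\Pi<N\rtimes C$, which acts freely, properly discontinuously, and cocompactly on $N$. Since $C$ is compact, $\Pi$ is discrete and cocompact in $N\rtimes C$. Its image in $C$ is finite by Theorem~\ref{thm:classical}(3). Hence $\Pi\backslash N$ is an infranilmanifold, and $\Phi$ descends to a $C^r$ diffeomorphism $\varphi\colon M\to\Pi\backslash N$.

For $\gamma\in\Gamma$, any lift of $\alpha(\gamma)$ to $\widetilde M$ preserves $\nabla$ and normalizes the deck group. By Proposition~\ref{prop:develop}, $\Phi$ conjugates it to an element of $N\rtimes\Aut(N)$ normalizing $\Pi$. Thus $\varphi\circ\alpha(\gamma)\circ\varphi^{-1}$ is affine. If $\alpha$ is $C^\infty$, then the same $P$, $\nabla$, and $\Phi$ serve for every $r$, and $\varphi$ is $C^\infty$. This proves Theorem~\ref{thm:main}. \qed

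\end{document}
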